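\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\E{\mathbb{E}}
\def\YY{\mathcal{Y}}
\def\eps{\varepsilon}
\def\Ga{\Gamma}
\def\La{\Lambda}
\def\Th{\Theta}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title{Entropy and graph sketches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Entropy inequality, distributed sketching, broadcast congested clique,
maximal matching, maximal independent set}

\begin{abstract}
In the distributed sketching model each vertex of an $n$-vertex graph sees its
own neighbors and sends one message to a referee. We prove that messages of
$\Omega(n)$ bits are needed to find a maximal matching or a maximal independent
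set. This is optimal, and it closes the gap left open by Assadi, Kol and Oshman,
whose bound was $n^{1/2-o(1)}$.

If a second round is allowed, the answer for both problems is $\sqrt n$ up to
logarithmic factors.

The proofs treat the edges as independent random seeds and measure the
information carried by each seed. They also give the one-round cost of
approximating maximum matchings and minimum vertex covers.
\end{abstract}

\maketitle

\section{Introduction}

Many global questions about a graph can be answered from short summaries of the
neighborhoods of its vertices. A polylogarithmic number of bits per vertex is
enough to find a spanning forest \cite{AGM} or a $(\Delta+1)$-coloring
\cite{ACK}. Assadi, Kol and Oshman \cite{AKO} discovered that maximal matchings
and maximal independent sets behave differently: they require $n^{1/2-o(1)}$
bits per vertex. The only known upper bound is the trivial $n$, and closing this
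gap was left as an open problem.

The difficulty is that every edge is seen by two vertices. Their messages can be
arranged to cancel, so lower bounds for players with disjoint inputs do not carry
over. Systems of this kind, in which each output is a function of some specified
independent seeds, are the subject of the entropy inequalities of Cs\'oka,
Harangi and Vir\'ag \cite{CHV}. In this paper we adopt their viewpoint
and close the gap, both for one round and for two.

\subsection{The setup}

The input is a graph on the set of \emph{labels} $[n]$. A \emph{protocol} with
\emph{bandwidth} $b\ge1$ runs in rounds. In each round all vertices
simultaneously write $b$ bits on a blackboard. The message of a vertex is an
arbitrary function of its label, its set of neighbors, a public random string
$\rho$, and the messages of the earlier rounds. At the end a referee, who sees
only $\rho$ and the blackboard, gives an output. The protocol \emph{solves} a
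problem if on every graph the output is correct with probability at least $2/3$.
Private coins can be regarded as part of $\rho$. This model is also known as the
broadcast congested clique.

\subsection{The one-round version}

Our first result says that one cannot save more than a constant factor over
sending the whole neighborhood.

\begin{introthm}\label{thm:one}
Every one-round protocol that finds a maximal matching, or a maximal independent
set, has bandwidth $\Omega(n)$.
\end{introthm}

A maximal matching is a $2$-approximation of the maximum matching, so the first
half is contained in the next statement.

\begin{introthm}\label{thm:approx}
Let $1\le\alpha\le n$, and consider one-round protocols.
\begin{enumerate}
\item[(a)] Finding a matching of at least $1/\alpha$ times the maximum size
requires bandwidth $\Omega(n/\alpha^2)$. Bandwidth $O((1+n/\alpha^2)\log n)$ is
enough.
\item[(b)] The bandwidth required for finding a vertex cover of at most $\alpha$
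times the minimum size is of order $n/\alpha$.
\end{enumerate}
The lower bounds hold already for bipartite graphs.
\end{introthm}

The analogous trade-offs for dynamic streams were found in \cite{AKLY,DK}. They
do not imply lower bounds here, because our messages need not be linear in the
neighborhood.

\subsection{The two-round version}

For $r$ rounds, Assadi, Kol and Zhang \cite{AKZ} proved the lower bound
$\Omega(n^{1/20^{r+1}})$ for both problems. For $r=2$ this is $n^{1/8000}$,
while the known protocols \cite{LMSV,GGKMR} use about $\sqrt n$ bits. We show
that these protocols have the right exponent.

\begin{introthm}\label{thm:two}
Every two-round protocol that finds a maximal matching, or a maximal independent
set, has bandwidth $\Omega(\sqrt{n/\log n})$. The same holds for
$\alpha$-approximate maximum matching, for any fixed $\alpha$. For the first two
problems bandwidth $O(\sqrt n\log^2 n)$ is enough.
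\end{introthm}

To our knowledge, the bounds of \cite{AKO} and \cite{AKZ} were the best
available for one and for two rounds, respectively.

\subsection{Proof method}

Three of our steps have analogues in \cite{CHV}. The entropy of the output is split into
the gains made when the seeds are exposed in turn. A larger family of outputs
gains at least as much from each seed. Finally, symmetry converts a bound on the
total gain into a bound for one seed. (The first step is also the usual direct
sum argument of information complexity \cite{BJKS}.)

For us the seeds are edges. We wish to hide a particular edge $uu'$, and for
this we place a dense random bipartite graph, the \emph{screen}, next to it.
Each vertex of the screen is asked for a second message: the one it would send
if it were $u$ or $u'$. In this doubled family of messages $uu'$ is just one of
$m^2$ symmetric seeds, while the family has only $O(bm)$ bits. Hence the gain
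from $uu'$ is $O(b/m)$.

With two rounds this breaks down, since the second messages depend on the first
transcript, which depends on $u$ and $u'$. We use two further screens to conceal
$u$ and $u'$ during the first round. Resampling these screens then gives a single
first transcript that serves for almost all candidate pairs.

Some ingredients have been used before. Two messages per vertex appear in the
reductions of Becker et al.\ \cite{Becker}. Dark and Konrad \cite{DK} hide a
matching behind a dense random graph in the streaming model. Joining copies of
an instance by complete bipartite graphs, to control independent sets, comes
from \cite{ACK,CDK} and is used in \cite{AKO}. Resampling inputs to fit a given
transcript is the basic move of round elimination \cite{MNSW,AKZ}.

\subsection*{Outline of the paper}
Sections \ref{sec:one} and \ref{sec:two} give conditions under which an edge is
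hidden from one-round and two-round protocols. Section \ref{sec:appl} derives
Theorems \ref{thm:one}--\ref{thm:two} from them, and Section \ref{sec:beyond}
says what remains open. Three lemmas on entropy are proved in the Appendix
(Section \ref{sec:app}). Entropies use natural logarithms, so a string of $b$
bits has entropy at most $b$.

\section{One-round setting}\label{sec:one}

\subsection{The information carried by one seed}

\begin{lemma}\label{lem:seeds}
Let $Z_1,\dots,Z_N$ be independent and identically distributed, let $\Th$ be
independent of them, and let $T$ be arbitrary. Let $J$ be uniform on $[N]$ and
independent of all these. If $V$ is generated from $(\Th,T,J)$ using fresh
randomness, then
\[
I(Z_J;V)\le\frac1N\,I(Z_1,\dots,Z_N;T\mid\Th).
\]
\end{lemma}

\begin{proof}
The gain from the $j$-th seed is
\[
h(j)=H(T\mid\Th,Z_1,\dots,Z_{j-1})-H(T\mid\Th,Z_1,\dots,Z_j).
\]
These gains add up to $I(Z_1,\dots,Z_N;T\mid\Th)$. By independence,
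\[
h(j)=I(Z_j;T,Z_1,\dots,Z_{j-1}\mid\Th)\ge I(Z_j;T\mid\Th).
\]
Since $Z_J$ is independent of $(\Th,J)$, data processing gives
$I(Z_J;V)\le I(Z_J;T\mid\Th,J)\le\frac1N\sum_jh(j)$.
\end{proof}

\subsection{Templates and screens}

A \emph{template} is a set of $n$ \emph{positions} in which every pair has one
of three statuses: \emph{edge}, \emph{non-edge} or \emph{coin}. It defines a
random input as follows. Choose a uniform bijection $\theta$ from the positions
to $[n]$, and an independent fair bit $x_{aa'}$ for every pair of labels. Join
$\theta(v)$ to $\theta(w)$ if $vw$ is an edge, or if $vw$ is a coin and
$x_{\theta(v)\theta(w)}=1$.

The \emph{view} consists of $\theta$, $\rho$ and the blackboard. It determines
the output. For a given template, protocol and pair $uu'$, we write $P_1$ and
$P_0$ for the laws of the view when $uu'$ is made an edge and a non-edge,
respectively.

\begin{definition}\label{def:screen}
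Let $u$ be a position and $\La$ a nonempty set of other positions. A
\emph{screen of size $m$} for $(u,\La)$ is a pair $(A,A')$ of disjoint
$m$-element sets, avoiding $\{u\}\cup\La$, such that:
\begin{enumerate}
\item[(i)] all pairs inside $A\cup\{u\}$, and all pairs inside $A'\cup\La$, are
non-edges;
\item[(ii)] all pairs between $A\cup\{u\}$ and $A'\cup\La$ are coins, except
possibly those between $u$ and $\La$;
\item[(iii)] each \emph{remaining} position, that is, each position outside
these two sets, has the same status with all members of $A$, and the same status
with all members of $A'$.
\end{enumerate}
If $\La=\{u'\}$, we speak of a screen for $uu'$.
\end{definition}

Suppose that $\La=\{\lambda_1,\dots,\lambda_D\}$ and $m=D(k-1)$. Split $A'$ into
sets $A'_1,\dots,A'_D$ of size $k-1$, and put
\[
C=\theta(A\cup\{u\}),\qquad C_i=\theta(A'_i\cup\{\lambda_i\}),\qquad
C'=C_1\cup\dots\cup C_D .
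\]
We divide the randomness into three parts.
\begin{itemize}
\item $X$ is the matrix of the bits $x$ between $C$ and $C'$. These are our
seeds.
\item $\Th$ consists of $\rho$, the sets $C,C_1,\dots,C_D$, the labels of the
remaining positions, and all the other bits $x$.
\item $J$ records which element of $C$ is $\theta(u)$, and which element of each
$C_i$ is $\theta(\lambda_i)$.
\end{itemize}
Index $C$ and each $C_i$ in increasing order. Then $X$, $\Th$ and $J$ are
independent, and $X$ and $J$ are uniform. What is left of $\theta$ is the order
of the labels within $A$ and within the sets $A'_i$. It does not affect the
graph and can be generated from fresh randomness.

\begin{lemma}[Doubled messages]\label{lem:double}
Assume that the pairs between $u$ and $\La$ are coins. There is a string $T$ of
$2b(|C|+|C'|)$ bits, determined by $(\Th,X)$, such that the first-round
transcript is determined by $(\Th,T,J)$.
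\end{lemma}

\begin{proof}
Let $a\in C$. Whatever $J$ is, $a$ has no neighbor in $C$, and its neighbors in
$C'$ are given by its row of $X$. Its other neighbors are determined by $\Th$
once we know whether $a=\theta(u)$; here we use (iii). So, given $(\Th,X)$,
there are only two possible neighborhoods for $a$, and $J$ selects one of them.
The same holds for $a\in C_i$, according to whether $a=\theta(\lambda_i)$.

Let $T$ list the first-round messages for both neighborhoods, for every
$a\in C\cup C'$. The neighborhood of any other vertex is determined by
$(\Th,J)$, and therefore so is its message.
\end{proof}

\subsection{Hiding an edge}

\begin{theorem}[One-round version]\label{thm:hide1}
Suppose that $uu'$ has a screen of size $m$. For every one-round protocol of
bandwidth $b$, and every event $E$ determined by the view,
\[
\TV(P_0,P_1)\le\sqrt{\frac{8b}{m+1}}
\qquad\text{and}\qquad
P_1(E)\le2P_0(E)+\frac{32b}{m+1}.
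\]
\end{theorem}

\begin{proof}
Make $uu'$ a coin. Its value is the entry $X_J$, and $P_0,P_1$ are the
conditional laws of the view given this entry. By Lemma \ref{lem:double} the
view is generated from $(\Th,T,J)$, where $T$ has $4b(m+1)$ bits. There are
$(m+1)^2$ seeds, so Lemma \ref{lem:seeds} bounds the mutual information between
$X_J$ and the view by $4b/(m+1)$. Now apply Lemma \ref{lem:bit}.
\end{proof}

\begin{remark}
The coins between $A$ and $A'$ are essential. Without them, and with no
remaining positions, the presence of $uu'$ could be read off by subtracting the
degrees of the vertices in $\theta(A')$ from the degree of $\theta(u)$.
\end{remark}

\section{Two-round setting}\label{sec:two}

\subsection{Hiding a star}

We first show that a screen hides a whole star during one round. Given a screen
$(A,A')$ for $(u,\La)$, let $Y$ denote the bits $x$ between $\theta(A\cup\{u\})$
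and $\theta(A'\cup\La)$, other than those between $\theta(u)$ and $\theta(\La)$.
The \emph{extended view} consists of $\theta$, $\rho$, the first-round
transcript, and all bits $x$ except $Y$.

\begin{lemma}\label{lem:star}
Let $|\La|=D$, let $k\ge2$, and suppose that $(u,\La)$ has a screen of size
$m=D(k-1)$. Let $1\le\ell\le k$. If the statuses of the pairs between $u$ and
$\La$ are changed in any way, then the law of the extended view changes by at
most
\begin{equation}\label{eq:eps}
\eps=2\left(\sqrt{\frac{D}{2k}}+\sqrt{\frac{6b\ell}{k}}+D2^{-\ell}\right)
\end{equation}
in total variation.
\end{lemma}

\begin{proof}
The $D$ bits $x_{\theta(u)\theta(\lambda_i)}$ are independent of $\theta$,
$\rho$ and the other bits. Once we condition on them, each of the two templates
puts a fixed pattern $h\in\{0,1\}^D$ between $u$ and $\La$. Let $V$ be the
extended view without these $D$ bits. It suffices to show that, for every
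pattern $h$, the law of $V$ is within $\eps/2$ of a law that does not depend on
$h$.

For that law we take the template in which the pairs between $u$ and $\La$ are
coins. The pattern $h$ is obtained from it by conditioning on the values of
these coins. Let $R\in\{0,1\}^{D\times k}$ be the row of $X$ that belongs to
$\theta(u)$. Let $j\in[k]^D$ record the places of the labels $\theta(\lambda_i)$
in the sets $C_i$. Put $W=(\Th,T,\theta(u))$, with $T$ from Lemma
\ref{lem:double}.

Then $j$ is uniform and independent of $(R,W)$, and $V$ is generated from
$(W,j)$. The conditioning event is $\{R_{i,j_i}=h_i\text{ for all }i\}$. Lemma
\ref{lem:seeds}, with the rows of $X$ as seeds, gives
\[
I(R;W)\le\frac{2b(2m+1+D)}{m+1}\le6b .
\]
The claim now follows from Lemma \ref{lem:row}.
\end{proof}

\subsection{The general theorem}

\begin{definition}\label{def:double}
Let $(Q,Q')$ be a screen of size $q$ for $uu'$. Let $\La$ be the set of remaining
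positions whose status with $u$ differs from their status with $Q$. Define $\La'$
in the same way for $u'$ and $Q'$. We say that $uu'$ is \emph{doubly screened}
with parameters $(q,D,k)$ if $|\La|=|\La'|=D$, and there are screens $(A,A')$
for $(u,\La)$ and $(B,B')$ for $(u',\La')$, both of size $D(k-1)$, such that
\[
\{u\}\cup\La\cup A\cup A',\qquad\{u'\}\cup\La'\cup B\cup B',\qquad Q\cup Q'
\]
are pairwise disjoint.
\end{definition}

\begin{theorem}[Two-round version]\label{thm:hide2}
For every $\gamma\in(0,1)$ there is a constant $\kappa\ge2$ with the following
property. Suppose that $uu'$ is doubly screened with
\[
q\ge\kappa b\qquad\text{and}\qquad k\ge\kappa\,(D+b\log(2D)).
\]
Then $\TV(P_0,P_1)\le\gamma$ for every two-round protocol of bandwidth $b$.
\end{theorem}

\begin{proof}
Put $\delta=\gamma/13$ and $\ell=\lceil\log_2(D/\delta)\rceil$, and let $\eps$ be
as in \eqref{eq:eps}. We have $\ell\le k$ if $\kappa$ is large. Let $\Ga$ be the
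given template with $uu'$ made a coin. Define $C,C',X,\Th,J$ with respect to the
screen $(Q,Q')$, so that $|C|=|C'|=q+1$.

To \emph{promote} $u$ means to give it the same statuses with $\La$ as the
members of $Q$ have. Promoting $u'$ is defined similarly. Let $\Ga^1$ be $\Ga$
with $u'$ promoted, and let $\Ga^+$ be $\Ga$ with both promoted. The pairs
$(A,A')$ and $(B,B')$ are screens in all three templates. In $\Ga^+$ the
positions $u$ and $u'$ are interchangeable with those of $Q$ and $Q'$. Hence the
graph $G^+$ defined by $\Ga^+$ depends on $(\Th,X)$ but not on $J$. Let $\Pi$ be
its first-round transcript.

\emph{Step 1: repairs.} For $a\in C$ put $K_a=\{a\}\cup\theta(\La\cup A\cup A')$.
Let $Y_a$ be the bits between $\theta(A)\cup\{a\}$ and $\theta(A'\cup\La)$, other
than those between $a$ and $\theta(\La)$. For a possible value $y$ of $Y_a$,
obtain $G_a(y)$ from $G^+$ by two changes: replace $Y_a$ by $y$, and give $a$ the
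statuses with $\theta(\La)$ that $u$ has with $\La$ in $\Ga$. Only pairs inside
$K_a$ are affected.

Let $\YY_a$ be the set of those $y$ for which every vertex of $K_a\setminus\{a\}$
sends the same first message in $G_a(y)$ as in $G^+$. These vertices see no entry
of $X$, so $\YY_a$ depends only on $\Th$. Let $\YY^*_a\subseteq\YY_a$ consist of
those $y$ for which the first message of $a$ is also unchanged. If
\begin{equation}\label{eq:large}
\YY^*_a\ne\emptyset\qquad\text{and}\qquad|\YY^*_a|\ge\delta2^{-b}|\YY_a|,
\end{equation}
choose the \emph{repair} $Y'_a$ uniformly from $\YY^*_a$. Let $M_a$ be the second
message of $a$ in $G_a(Y'_a)$ when the blackboard shows $\Pi$. If
\eqref{eq:large} fails, set $Y'_a=\bot$ and let $M_a$ be the zero string.

Do the same for every $a\in C'$, using $\La',B,B'$. All repairs are chosen
independently given $(\Th,X)$, and independently of $J$.

\emph{Step 2: the gain from one seed.} Let $T$ contain, for every $a\in C\cup C'$,
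the two messages of $a$ in $G^+$, the repair $Y'_a$, and $M_a$. Let $\nu_a$ give
mass $1/2$ to $\bot$ and spread mass $1/2$ uniformly over $\YY_a$. (If $\YY_a$ is
empty, all the mass goes to $\bot$.) This measure depends only on $\Th$. By
\eqref{eq:large}, the conditional law of $Y'_a$ given $(\Th,X)$ has density at
most $2^{b+1}/\delta$ with respect to $\nu_a$. Lemma \ref{lem:product} therefore
bounds the information in the repairs, and the messages add at most $3b$ per
vertex:
\begin{equation}\label{eq:total}
I(X;T\mid\Th)\le2(q+1)\bigl(4b+\log(2/\delta)\bigr).
\end{equation}

Now let $c=\theta(u)$ and $c'=\theta(u')$. If neither $Y'_c$ nor $Y'_{c'}$ is
$\bot$, let $G^*$ be the graph obtained from $G^+$ by making the changes for both
$c$ and $c'$. Let $V^*$ be the view on $G^*$, and put $V^*=\bot$ otherwise.

We claim that $V^*$ is generated from $(\Th,T,J)$. The sets $K_c$ and $K_{c'}$
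are disjoint, so the two changes do not interact, and the first-round transcript
of $G^*$ is $\Pi$. This is determined by $(\Th,T)$. In the second round:
\begin{itemize}
\item $c$ and $c'$ send $M_c$ and $M_{c'}$;
\item the other vertices of $C\cup C'$ lie outside $K_c\cup K_{c'}$, so they send
the same messages as in $G^+$;
\item the neighborhoods of all further vertices are determined by
$\Th,J,Y'_c,Y'_{c'}$.
\end{itemize}
This proves the claim. By \eqref{eq:total} and Lemma \ref{lem:seeds},
\begin{equation}\label{eq:eta}
I(X_J;V^*)\le\eta:=\frac{2\,(4b+\log(2/\delta))}{q+1}.
\end{equation}

\emph{Step 3: the repaired graph has nearly the right law.} Let $Z$ be the
extended view for the screen $(A,A')$. The sets $\YY_c$ and $\YY^*_c$ can be
computed from $Z$, so $Y'_c$ is produced from $Z$ by a fixed random rule.

Suppose for a moment that $Z$ is drawn under $\Ga^1$. Given all of $Z$ except the
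message of $c$, the variable $Y_c$ is uniform on $\YY_c$. The message of $c$
splits $\YY_c$ into at most $2^b$ classes. The class containing $Y_c$ is
$\YY^*_c$, and it violates \eqref{eq:large} with probability at most $\delta$.
Given $Z$, the variable $Y_c$ is uniform on $\YY^*_c$. Thus $(Z,Y'_c)$ would be
within $\delta$ of $(Z,Y_c)$ in total variation.

In fact $Z$ is drawn under $\Ga^+$. By Lemma \ref{lem:star} this costs a further
$\eps$. Hence $(\theta,\rho,G_c(Y'_c))$ is within $\eps+\delta$ of the input
defined by $\Ga^1$, together with its $\theta$ and $\rho$.

The sets $\YY_{c'}$ and $\YY^*_{c'}$ involve only pairs meeting $K_{c'}$, and the
first repair changed none of these. So the second repair is the same random rule,
for the screen $(B,B')$, applied to the result of the first. Repeating the
argument with $\Ga^1$ and $\Ga$ in place of $\Ga^+$ and $\Ga^1$, we find that
$(\theta,\rho,G^*)$ is within $2(\eps+\delta)$ of the corresponding triple for
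$\Ga$.

\emph{Step 4: conclusion.} The fair bit $X_J$ tells whether $cc'$ is an edge,
both in $G^*$ and in the graph defined by $\Ga$. Let $P^*_0,P^*_1$ be the
conditional laws of $V^*$ given this bit. Step 3 gives
$\TV(P_0,P_0^*)+\TV(P_1,P^*_1)\le4(\eps+\delta)$. By \eqref{eq:eta} and Lemma
\ref{lem:bit},
\[
\TV(P_0,P_1)\le\sqrt{2\eta}+4(\eps+\delta).
\]
As $\kappa\to\infty$, the quantity $\eta$ and the two square roots in
\eqref{eq:eps} tend to zero, uniformly in $b,q,D,k$. Also $D2^{-\ell}\le\delta$.
The bound is therefore at most $13\delta=\gamma$ for large $\kappa$.
\end{proof}

\section{Applications}\label{sec:appl}

In the templates below, all pairs that are not mentioned are non-edges, and
isolated positions are added to bring the total to $n$. Since $\theta$ is
uniform, positions that are exchanged by an automorphism of the template are
treated alike by the output.

\subsection{Matchings}

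We may assume that the referee always outputs a set of disjoint pairs.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:approx}(a)]
Let $N=\lfloor n/5\rfloor$ and $m=\lfloor N/(4\alpha)\rfloor$. We may assume
$\alpha\le N/12$, since otherwise the bound follows from $b\ge1$. Take sets
$A,A'$ of size $m$ and $U,U'$ of size $2N$. The pairs in $A\times A'$,
$A\times U'$ and $U\times A'$ are coins. Between $U$ and $U'$ place $N$ disjoint
\emph{special} edges. The template is bipartite, and $(A,A')$ is a screen for
each special edge.

Fix a special edge $uu'$, and let $E$ be the event that the output contains
$\theta(u)\theta(u')$. A correct output has at least $N/\alpha$ edges. At most
$2m\le N/(2\alpha)$ of them are not special, so by symmetry
$P_1(E)\ge1/(3\alpha)$.

If $uu'$ is a non-edge, then $u'$ is interchangeable with the $N$ positions of
$U'$ that have no special edge. Hence $P_0(E)\le1/(N+1)$. Theorem
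\ref{thm:hide1} gives
\[
\frac1{3\alpha}\le\frac2{N+1}+\frac{32b}{m+1}
\le\frac1{6\alpha}+\frac{128\alpha b}{N},
\]
that is, $b\ge N/(768\alpha^2)$.
\end{proof}

\begin{proof}[Proof of the lower bound for matchings in Theorem \ref{thm:two}]
Fix $\alpha$; maximal matchings are covered by $\alpha=2$. Take $\kappa$ from
Theorem \ref{thm:hide2} for $\gamma=1/(5\alpha)$, and set
\begin{gather*}
q=\lceil\kappa b\rceil,\qquad N=\lceil8\alpha q\rceil,\qquad D=2N-1,\\
k=\lceil\kappa(D+b\log(2D))\rceil,\qquad m=D(k-1),\qquad
K=\lceil16\alpha m/N\rceil .
\end{gather*}
Take $K$ \emph{blocks}, each a copy of the previous template. The $i$-th block
has sets $Q_i,Q'_i$ of size $q$ in the roles of $A,A'$, sets $U_i,U'_i$ of size
$2N$, and $N$ special edges. Add four sets $A,A',B,B'$ of size $m$. Put coins on
$A\times A'$ and $B\times B'$. Also put coins between $A'\cup B$ and every
$Q_i\cup U_i$, and between $A\cup B'$ and every $Q'_i\cup U'_i$.

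A special edge $uu'$ of the first block has the screen $(Q_1,Q'_1)$, with
$\La=U'_1\setminus\{u'\}$ and $\La'=U_1\setminus\{u\}$. The pairs $(A,A')$ and
$(B,B')$ show that it is doubly screened with parameters $(q,D,k)$.

A correct output has at least $KN/\alpha$ edges, of which at most
$4m+2Kq\le KN/(2\alpha)$ are not special. As before,
\[
P_1(E)\ge\frac1{3\alpha},\qquad P_0(E)\le\frac1{N+1}\le\frac1{8\alpha}.
\]
The difference exceeds $\gamma$, contradicting Theorem \ref{thm:hide2}. So the
template, which has $O_\alpha(b^2\log(2b))$ positions, must have more than $n$
of them. This gives $b=\Omega_\alpha(\sqrt{n/\log n})$.
\end{proof}

\subsection{Vertex covers}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:approx}(b)]
Use the one-round template for matchings with no special edges, and with
$m=\lfloor N/(6\alpha)\rfloor$. Fix $u\in U$ and $u'\in U'$. Let $E$ be the event
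that the output contains neither $\theta(u)$ nor $\theta(u')$.

If $uu'$ is an edge, then $E$ implies an error, so $P_1(E)\le1/3$. If it is not,
a correct output has at most $2\alpha m\le N/3$ vertices. By the symmetry within
$U$ and within $U'$, we get $P_0(E)\ge2/3-1/6$. Theorem \ref{thm:hide1} yields
$8b/(m+1)\ge1/36$, so $b=\Omega(n/\alpha)$.
\end{proof}

\subsection{Independent sets}

The following template will be called the \emph{core}. For each $t\in\{0,1\}^2$
take sets $Q_t,Q'_t$ of size $q$ and a \emph{special pair} $u_tu'_t$. Write
$S_t=Q_t\cup\{u_t\}$ and $S'_t=Q'_t\cup\{u'_t\}$. All pairs between $S_t$ and
$S'_t$, other than the special one, are coins. Join $Q_s$ completely to $Q_t$ by
edges if $s_1\ne t_1$. Join $Q'_s$ completely to $Q'_t$ if $s_2\ne t_2$.

An independent set can meet the sets $Q_s$ for only one value of $s_1$, and the
sets $Q'_s$ for only one value of $s_2$. Hence it misses $Q_t\cup Q'_t$ for some
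$t$. If the set is maximal and $u_tu'_t$ is a non-edge, it must then contain both
$u_t$ and $u'_t$.

\begin{proof}[Proof of Theorem \ref{thm:one} for independent sets]
Take the core with $q=\lfloor n/8\rfloor-1$. Let $E$ be the event that the output
contains both labels of some special pair. If no special pair is an edge, $E$ has
probability at least $2/3$. If all four are edges, it has probability at most
$1/3$.

Turn the special pairs into edges one at a time. At some step the law of the view
moves by at least $1/12$. At every step $(Q_t,Q'_t)$ is a screen for $u_tu'_t$,
so Theorem \ref{thm:hide1} gives $b\ge(q+1)/1152$.
\end{proof}

\begin{proof}[Proof of the lower bound for independent sets in Theorem
\ref{thm:two}]
Take $\kappa$ for $\gamma=1/25$. Put $q=\lceil\kappa b\rceil$, $D=2q$,
$k=\lceil\kappa(D+b\log(2D))\rceil$ and $m=D(k-1)$. For each $t$ add to the core
four \emph{outer} sets $A_t,A'_t,B_t,B'_t$ of size $m$, with coins on
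\begin{gather*}
A_t\times A'_t,\qquad S_t\times A'_t,\qquad A_t\times S_s\quad(s_1\ne t_1),\\
B_t\times B'_t,\qquad S'_t\times B'_t,\qquad B_t\times S'_s\quad(s_2\ne t_2).
\end{gather*}
Take two copies of the result. Join every outer position of one copy to every
outer position of the other by an edge.

For the special pair $u_tu'_t$ of either copy we have, within that copy,
\[
\La=\bigcup_{s_1\ne t_1}Q_s,\qquad\La'=\bigcup_{s_2\ne t_2}Q'_s .
\]
These sets are disjoint, have size $D$, and span only non-edges. The pairs
$(A_t,A'_t)$ and $(B_t,B'_t)$ are screens for $(u_t,\La)$ and $(u'_t,\La')$. So
each special pair is doubly screened, whichever of the other seven are edges.

An independent set misses all outer sets of one of the copies. If no special
pair is an edge, a maximal independent set therefore contains a special pair of
that copy. Turning the eight special pairs into edges one at a time, we find a
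step that moves the law of the view by at least $1/24>\gamma$. This contradicts
Theorem \ref{thm:hide2}, unless the template has more than $n$ positions. It has
$O(b^2\log(2b))$ positions, and the bound follows.
\end{proof}

\subsection{Upper bounds}

These follow from standard ideas; we include them to justify the claims of
optimality.

For Theorem \ref{thm:approx}(b), split the labels into $O(n/\alpha)$ groups of
size at most $\alpha$. Each vertex reports which groups contain a neighbor of it.
The referee finds a minimum vertex cover of the contracted graph, keeping loops,
and outputs the union of the chosen groups.

For Theorem \ref{thm:approx}(a) we may assume $\alpha\ge32$. Each non-isolated
vertex sends $t=\lceil64n/\alpha^2\rceil$ independent random neighbors, and the
referee outputs a maximum matching among the reported edges. Let $\mu\ge1$ be the
optimum and $s=\lceil\mu/\alpha\rceil$. The case $s=1$ is clear, so let $s\ge2$,
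whence $s\le2\mu/\alpha$.

Go through the edges of a fixed maximum matching, growing a matching of reported
edges until it has size $s$. Whenever both ends of the current edge are
uncovered, inspect the sample of one end. That vertex has an uncovered neighbor
and fewer than $2s$ covered ones. So the matching grows with probability at least
$p=\frac12\min(1,t/(2s))$. Unless size $s$ is reached, at least $\mu-2s\ge\mu/2$
samples are inspected. Since $\mu p/2\ge4s\ge8$, Chebyshev's inequality for the
binomial distribution bounds the failure probability by $2/9$.

For Theorem \ref{thm:two} we recall the protocols of \cite{LMSV,GGKMR}, with
$t=\lceil\sqrt n\rceil$. For matchings, each vertex first writes $t$ random
neighbors, and the vertices are matched greedily, in order, along their own
samples. For independent sets, each vertex first writes its adjacencies to $t$
public random vertices, and the greedy algorithm is run on these.

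In both cases everybody then knows which vertices \emph{survive}, that is, are
unmatched or undominated. A given vertex survives with more than $3n\log n/t$
surviving neighbors with probability at most $(1-3\log n/t)^t\le n^{-3}$. So
$O(\sqrt n\log^2n)$ bits per vertex suffice to write down the surviving graph in
the second round.

\section{Beyond two rounds}\label{sec:beyond}

Logarithmic gaps remain in Theorems \ref{thm:approx}(a) and \ref{thm:two}. For
$r\ge3$ rounds we do not improve on \cite{AKZ}. Iterating the protocols above
gives bandwidth $n^{1/r}$ up to logarithmic factors, and our results show that
this exponent is correct for $r\le2$.

A third round would require hiding a star during two rounds, and hence repairing
its center and all of its leaves at once. The sets $K_a$ of these vertices
overlap, so their repairs are no longer independent. It would be very interesting
to get around this, and in particular to decide whether polylogarithmic bandwidth
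requires more than $O(\log\log n)$ rounds.

\section{Appendix}\label{sec:app}

We write $\KL$ for relative entropy and use Pinsker's inequality
$\TV\le\sqrt{\KL/2}$. All random variables may be taken to be finite, as there
are only finitely many deterministic protocols for given $n$, $b$ and number of
rounds. The first two lemmas are standard.

\begin{lemma}\label{lem:bit}
Let $\xi$ be a fair bit with $I(\xi;V)\le\eta$, and let $P_0,P_1$ be the
conditional laws of $V$ given $\xi$. Then $\TV(P_0,P_1)\le\sqrt{2\eta}$, and
$P_1(E)\le2P_0(E)+8\eta$ for every event $E$.
\end{lemma}

\begin{proof}
With $M=(P_0+P_1)/2$ we have $\KL(P_0\|M)+\KL(P_1\|M)\le2\eta$. Since
$\TV(P_i,M)=\TV(P_0,P_1)/2$, the first claim follows from Pinsker's inequality.

The inequality $-\log z\ge1-z$, applied to $z=\sqrt{M/P_i}$, gives
$\KL(P_i\|M)\ge\|\sqrt{P_i}-\sqrt M\|_2^2$. Hence
$\|\sqrt{P_0}-\sqrt{P_1}\|_2\le2\sqrt\eta$, and so
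$\sqrt{P_1(E)}\le\sqrt{P_0(E)}+2\sqrt\eta$. Squaring gives the second claim.
\end{proof}

\begin{lemma}\label{lem:product}
Suppose that $Y_1,\dots,Y_N$ are conditionally independent given $X$, and that
the conditional law of $Y_a$ always has density at most $L$ with respect to a
fixed probability measure $\nu_a$. Then $I(X;Y_1,\dots,Y_N)\le N\log L$.
\end{lemma}

\begin{proof}
The mutual information is at most the expected relative entropy of the
conditional law of $(Y_1,\dots,Y_N)$ with respect to any fixed measure. Take the
product of the $\nu_a$.
\end{proof}

The last lemma says that a prescribed pattern can be planted at random places of
a random array without being noticed by a short message.

\begin{lemma}\label{lem:row}
Let $R$ be uniform on $\{0,1\}^{D\times k}$ and let $I(R;W)\le\beta$. Let $j$ be
uniform on $[k]^D$ and independent of $(R,W)$. Fix $h\in\{0,1\}^D$ and
$1\le\ell\le k$. Conditioning on $\{R_{i,j_i}=h_i\text{ for all }i\}$ changes the
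law of $(W,j)$ by at most
\[
\sqrt{\frac D{2k}}+\sqrt{\frac{\beta\ell}k}+D2^{-\ell}
\]
in total variation.
\end{lemma}

\begin{proof}
Call an entry of the $i$-th row \emph{good} if it equals $h_i$, and let $N_i$ be
the number of such entries. After the conditioning, $R$ has density
$\prod_i(2N_i/k)$. Given $R$, the law of $W$ is unchanged, and the $j_i$ are
independent uniform good places. The relative entropy of the new law of $R$ with
respect to the uniform law is
\[
\sum_i\E\Bigl[\frac{2N_i}k\log\frac{2N_i}k\Bigr]
\le\sum_i\operatorname{Var}\Bigl(\frac{2N_i}k\Bigr)=\frac Dk ,
\]
where the expectations refer to uniform $R$. So at a cost of $\sqrt{D/(2k)}$ we
may let $R$ be uniform again, while still choosing each $j_i$ among the good
places (arbitrarily if there are none).

Next let $S$ consist of $\ell$ uniformly chosen places in each row. Choose
$\tilde\jmath_i$ uniformly among the good places of $S$ in row $i$, or among all
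places of $S$ in that row if none is good. Given $R$, and given that $S$ has a
good place in row $i$, the index $\tilde\jmath_i$ is a uniform good place. Hence
replacing $j$ by $\tilde\jmath$ costs at most $D2^{-\ell}$.

By symmetry $\tilde\jmath$ is uniform on $[k]^D$. Since it is generated from
$(S,R_S)$, and $S$ is independent of both $W$ and $R_S$,
\[
I(W;\tilde\jmath)\le I(W;S,R_S)=I(R_S;W,S).
\]
We can generate $S$ as a uniform member of a random family of
$\lfloor k/\ell\rfloor$ disjoint sets of the same shape. Apply Lemma
\ref{lem:seeds} with this family as $\Th$, the restrictions of $R$ to its members
as seeds, and $T=W$. It bounds the right-hand side by
$\beta/\lfloor k/\ell\rfloor\le2\beta\ell/k$. By Pinsker's inequality,
$(W,\tilde\jmath)$ is within $\sqrt{\beta\ell/k}$ of the product of its
marginals, which is the original law of $(W,j)$.
\end{proof}

\end{document}
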